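\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bO}{{\mathbf O}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\Decl­areMathOperator{\Id}{Id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{On the connected components of the Maruyama moduli spaces}
\author{Claude}
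\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension at least $4$
with $\HH^1(X,\OO_X)=0$. We prove that every projective scheme defined over
$\overline\QQ$ is isomorphic to a union of connected components of a
Maruyama moduli space of semi-stable sheaves on $X$, and that these
components can be chosen to contain only $\mu$-stable vector bundles. In
particular, for each $n\ge4$, the connected components of the Maruyama
spaces of $\PP^n$ are exactly the connected projective schemes defined over
$\overline\QQ$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $X$ be a smooth polarized complex projective variety, and let
$\cM_X(\chi)$ be the Maruyama moduli space of the semi-stable sheaves on $X$
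with Hilbert polynomial $\chi$. It is a projective scheme \cite{Ma}. For
$X=\PP^2$ it is irreducible when it is not empty, and smooth at the stable
points \cite{DL}. On $\PP^n$ with $n\ge3$, few of its connected components
have been described. The basic examples come from the exact sequences
$$0\longrightarrow\OO_{\PP^n}^{\oplus k}\longrightarrow
\OO_{\PP^n}(1)^{\oplus(m+k)}\longrightarrow F\longrightarrow0.$$
The matrices of linear forms that appear here have a G.I.T. quotient, the
Kronecker moduli space $N(n+1,k,m+k)$, and Dr\'ezet \cite{Dr} asked when such
a quotient is a moduli space of sheaves. After the work of Mir\'o-Roig and
Trautmann on $\PP^3$ \cite{MT}, Cascini obtained:

\begin{thm}[\cite{Ca}]
If $m$ is odd and $n\le m<2n$, then $N(n+1,2,m+2)$ is isomorphic to a
connected component of a Maruyama space of $\PP^n$.
\end{thm}

For $m=n$ this component contains the Schwarzenberger bundles, and it
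compactifies the space of rational normal curves. Like all the components
given by the theorem, it is a smooth rational Fano variety.

One would like to know which schemes can occur as components. Locally there
is no restriction: Vakil \cite{Va} showed that, up to smooth morphisms, every
singularity of finite type over $\mathbb Z$ appears on some moduli space of
stable sheaves. But a local statement says nothing on the whole component.
Indeed the Hilbert schemes of projective spaces have arbitrary singularities
too, and yet any two points of such a scheme are joined by a chain of
rational curves \cite{Ha}. We will show that the Maruyama spaces obey no
global restriction either, even when $X$ is fixed.

\begin{thm}\label{main}
Let $X$ be a smooth polarized complex projective variety with $\dim X\ge4$
and $\HH^1(X,\OO_X)=0$. Let $Z$ be a complex projective scheme that can be
defined over $\overline\QQ$. Then $Z$ is isomorphic to a union of connected
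components of $\cM_X(\chi)$, for some $\chi$, and all the points of these
components are $\mu$-stable vector bundles.
\end{thm}

The isomorphism is one of schemes, so $Z$ may be reducible or non-reduced.
Since the Maruyama spaces of $\PP^n$ are defined over $\QQ$, we get a complete
answer on the projective space:

\begin{corol}
Let $n\ge4$. A connected complex projective scheme is isomorphic to a
connected component of some $\cM_{\PP^n}(\chi)$ if and only if it can be
defined over $\overline\QQ$.
\end{corol}

Thus, already on $\PP^4$, the stable vector bundles have compact moduli
components that are curves of any genus, abelian varieties, or non-reduced
points. A single Maruyama space can have any number of them at once.

The analogous statement for representations of quivers with relations is
known (see \cite{Re} and its references), but there the category is chosen
according to $Z$. On a fixed $X$ the difficulty is to prevent a family of
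sheaves from acquiring further deformations, while keeping each of its
members stable. We proceed as follows. Let $P$ be a rigid stable bundle. We
replace a pair $(F,K)$, where $F$ is a stable bundle and $K$ is a subspace of
$\Hom(P,F)$, by a single stable bundle with the same morphisms and the same
deformations (theorem \ref{encoding}). Nothing is assumed on the dimension of
$K$, nor on $\Ext^1(P,F)$, so this operation can both add parameters and
impose equations. It also produces new rigid bundles, and can be iterated. In
this way we obtain first a vector space with a rigid projective frame, and
then an arbitrary incidence problem in this space.

The encoding of equations by incidences is due to von Staudt and Mn\"ev
\cite{Mn}; it is used in \cite{Va} and, for toric bundles, in \cite{Pa}. The
pairs $(F,K)$ are a variant of the coherent systems of Le Potier \cite{LP}.
Deformations of kernel bundles were compared with those of such pairs by
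Fantechi and Mir\'o-Roig \cite{FM}. The stability of the kernel bundle of a
very positive sheaf of rank one was proved in \cite{ELM} on surfaces and in
\cite{Rk} in general. We need a version in which the trivial bundle is replaced
by another kernel bundle. This is theorem \ref{stability}, and it occupies
the next section.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

From now on $X$ is as in theorem \ref{main}, $n=\dim X$ and $\OO=\OO_X$.
Passing to a multiple of the polarization does not change the moduli spaces,
so we assume that $\OO(1)$ is very ample, of degree $e$. We denote by $C$ the
intersection of $n-1$ general hyperplane sections, and by $g$ its genus.
\emph{Stable} will always mean $\mu$-stable. An object is \emph{rigid} if all
its infinitesimal deformations are trivial. For a bundle $P$ this means
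$\Ext^1(P,P)=0$, so line bundles are rigid.

For a vector bundle $F$ and $d\gg0$ we define $\Phi_dF$ by
\begin{equation}\label{phi}
0\longrightarrow\Phi_dF\longrightarrow\HH^0(F(d))\otimes\OO(-d)
\longrightarrow F\longrightarrow0.
\end{equation}
Note that $\mu(\Phi_dF)<-d$. Given a bundle $P$ and a sheaf $Q$, let
$N(Q)\subseteq\Hom(\Phi_dP,Q)$ be the subspace of the maps that extend to
$\HH^0(P(d))\otimes\OO(-d)$.

\begin{thm}\label{stability}
Let $\Sigma$ be a bounded set of stable bundles, and let $P$ be a stable
bundle with $\mu(P)<\mu(F)$ for all $F\in\Sigma$. If $d\gg0$, then for every
$F\in\Sigma$:
\begin{enumerate}
\item $\Phi_dF$ is stable;
\item for every subspace $K$ with $N(F)\subseteq K\subseteq\Hom(\Phi_dP,F)$,
the evaluation $K\otimes\Phi_dP\to F$ is surjective and its kernel is stable.
\end{enumerate}
\end{thm}

The proof uses estimates of Le Potier--Simpson type (cf. \cite[\S3.3]{HL}).
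The constants implied by $O(\cdot)$ depend only on $X$, $\Sigma$ and $P$.

Let $Q$ be a torsion-free sheaf of rank $q$. We call \emph{slopes of $Q$ on
$C$} the Harder--Narasimhan slopes $a_1\ge\dots\ge a_q$ of the bundle $Q|_C$,
each repeated according to the rank of its factor. Put
$$b(Q)=\sum_{m\ge0}\binom{m+n-2}{n-2}h^0(Q|_C(-m)),$$
$$p(a)=e\binom{a/e+n}{n}+(1-g-e)\binom{a/e+n-1}{n-1}.$$

\begin{lemma}\label{sections}
\
\begin{enumerate}
\item For general $x\in\HH^0(\OO(1))$ and all $t\ge1$, both $h^0(Q)$ and
$h^0(Q/x^tQ(-t))$ are at most $b(Q)$.
\item $b$ is subadditive on short exact sequences of torsion-free sheaves.
\item $b(Q)\le\sum\beta(a_j)$ for a function $\beta$ that depends only on $X$.
We have $\beta(a)=0$ for $a<0$, $\beta(a)\le1+c_0\,a(1+a)^{n-1}$ for $a\ge0$
and some constant $c_0$, and $\beta(a)=p(a)+O(a^{n-2})$ for $a\to\infty$.
\item If $Q$ is $\mu$-semi-stable, then $a_j-a_{j+1}\le e$ for all $j$.
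\end{enumerate}
\end{lemma}

\begin{proof}
Let $H=\{x=0\}$. Filtering by the powers of $x$, we bound both numbers in (1)
by $\sum_{m\ge0}h^0(Q|_H(-m))$. The sheaf $Q|_H$ is torsion-free, so we can
repeat this until we reach $C$. Part (2) holds because the sequence stays
exact on $C$.

A semi-stable bundle of slope $y$ on $C$ has at most $\eta(y)$ independent
sections per unit of rank, where $\eta(y)$ is $0$ for $y<0$, $y+1$ for
$0\le y\le2g$, and $y+1-g$ for $y>2g$. So we can take
$\beta(a)=\sum_m\binom{m+n-2}{n-2}\eta(a-me)$, and (3) follows by summation.
Part (4) is the Grauert--M\"ulich theorem \cite[Theorem 3.1.2]{HL}.
\end{proof}

For $F\in\Sigma\cup\{P\}$ of rank $r$ we write
$$h_F=h^0(F(d)),\qquad D_F=\deg F(d),\qquad\nu_F=\frac{D_F}{r},\qquad
\rho_F=\frac{h_F-r}{D_F}.$$
These have order $d^n$, $d$, $d$ and $d^{n-1}$ respectively, and
$(\Phi_dF)(d)$ has slope $-1/\rho_F$. As polynomials in $d$, $\chi(F(d))$ and
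$r\,p(\nu_F)$ have the same difference of order $n-1$, namely
$\chi(F(d)|_C)$. Hence
$$\rho_F=\frac{p(\nu_F)}{\nu_F}\bigl(1+O(d^{-2})\bigr).$$
The logarithmic derivative of $p(\nu)/\nu$ is asymptotic to $(n-1)/\nu$.
Therefore, given $\epsilon,\gamma>0$, there is $c>0$ such that for $d\gg0$
\begin{equation}\label{gap}
\frac{p(\nu)}{\nu}\bigl(1+O(d^{-2})\bigr)\le\Bigl(1-\frac cd\Bigr)\rho_F
\qquad\text{whenever }\epsilon d\le\nu\le\nu_F-\gamma .
\end{equation}
We will decrease $c$ finitely many times without mention. In particular
\begin{equation}\label{PF}
\rho_P\le(1-c/d)\rho_F\qquad\text{for }F\in\Sigma .
\end{equation}

\begin{lemma}\label{key}
Let $d\gg0$ and let $F\in\Sigma\cup\{P\}$ have rank $r$. Let $Q$ be a globally
generated torsion-free sheaf such that either $\deg Q<D_F$, or $\deg Q=D_F$
and $\rk Q<r$. Then every morphism $\psi:Q\to F(d)$ satisfies
$$\dim\psi(\HH^0(Q))\le\rk Q+(1-c/d)\rho_F\deg Q .$$
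\end{lemma}

\begin{proof}
All the Harder--Narasimhan factors of $Q$ have non-negative degree. Let
$Q_0\subseteq Q$ collect those of slope $\ge\nu_F$. By hypothesis $\rk Q_0<r$,
so $\psi(Q_0)=0$ because $F$ is stable. We may thus replace $Q$ by $Q/Q_0$,
and it suffices to bound $b(Q)$ when $\deg Q\le D_F$ and
$\mu_{\max}(Q)<\nu_F$. Fix $\epsilon>0$ so small that
$c_0(1+2\epsilon d)^{n-1}\le\rho_F/2$ for $d\gg0$.

Let $G$ be a factor of slope $\nu\ge\epsilon d$. Its rank is at most
$D_F/\epsilon d=O(1)$. Hence $\nu\le\nu_F-\gamma$ for a constant $\gamma>0$,
and by lemma \ref{sections}(4) its slopes on $C$ are $\nu+O(1)$. Their average
is $\nu$, so $b(G)\le\rk G\,(p(\nu)+O(d^{n-2}))$. By (\ref{gap}),
$b(G)\le(1-c/d)\rho_F\deg G$.

Let now $G$ be a factor of slope $<\epsilon d$. It is a subsheaf of a globally
generated torsion-free sheaf of degree $\le D_F$, so its positive slopes on
$C$ have sum $\le D_F$. Only $O(1)$ of them can be $\ge\epsilon d$, and lemma
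\ref{sections}(4) shows that all of them are $\le\epsilon d+O(1)$. The
quotient $Q'$ of $Q$ that collects these factors is globally generated, so its
slopes on $C$ lie in $[0,2\epsilon d]$. Thus
$b(Q')\le\rk Q'+\frac12\rho_F\deg Q'$. We conclude by subadditivity.
\end{proof}

\begin{proof}[Proof of theorem \ref{stability}(1)]
Let $M=(\Phi_dF)(d)$, and let $M/S$ be a torsion-free quotient of negative
degree with $S\ne0$. Lemma \ref{key} applies to
$Q=(\HH^0(F(d))\otimes\OO)/S$ and gives
$\rk S\le(1-c/d)\rho_F(-\deg S)$. So $-\deg S\ge1$, and
\begin{equation}\label{margin}
\deg(M/S)+\frac{\rk(M/S)}{\rho_F}=-\deg S-\frac{\rk S}{\rho_F}\ge\frac cd .
\end{equation}
In particular $\mu(M/S)>\mu(M)$. The same is clear for the non-zero quotients
of non-negative degree.
\end{proof}

This argument applies to $P$ as well. For the rest of the section we twist
everything by $d$. We put $R=(\Phi_dP)(d)$, so that $N(Q)\subseteq\Hom(R,Q)$
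is the image of $\HH^0(P(d))^*\otimes\HH^0(Q)$, and we define
$$\delta(Q)=\deg Q+\frac{\rk Q}{\rho_P},\qquad
\kappa(Q)=\dim\Hom(R,Q)/N(Q).$$
The function $\delta$ is additive and vanishes on $R$. Since $R$ is stable,
$\delta\ge0$ on every sheaf that is generically a quotient of a sum of copies
of $R$.

\begin{lemma}\label{kappa}
Let $Q$ be a torsion-free quotient of $R^{\oplus k}$, with $k$ arbitrary, such
that $\delta(Q)\le D_F+1$ for some $F\in\Sigma$. Then
$$\kappa(Q)\le\frac{\rk Q}{\rk R}+O(d^{3n/2-1})\,\delta(Q).$$
\end{lemma}

\begin{proof}
We divide the proof into three steps.

\smallskip
I. \emph{For every torsion-free $Q$ we have $\kappa(Q)=O(b(Q))$.}
Fix surjections $\OO(-t_0)^{g_0}\to P$, with kernel $P'$, and
$\OO(-t_1)^{g_1}\to P'$. Let $t=d-t_0$. By (\ref{phi}), $\kappa(Q)$ is the
dimension of the image of the connecting map
$\Hom(R,Q)\to\Ext^1(P(d),Q)$. A class in this image becomes zero when pulled
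back by any section of $P(d)$. Hence the map
$$\Ext^1(P(d),Q)\longrightarrow\HH^1(Q(-t))^{g_0}$$
sends it to an element killed by $x^t$. The kernel of this map has dimension
at most $\dim\Hom(P'(d),Q)\le g_1h^0(Q)$. The kernel of
$x^t:\HH^1(Q(-t))\to\HH^1(Q)$ has dimension at most $h^0(Q/x^tQ(-t))$. By
lemma \ref{sections}(1), $\kappa(Q)\le(g_0+g_1)b(Q)$.

\smallskip
II. \emph{Let $G$ be torsion-free with $0<\delta(G)\le D_F+1$, and suppose
that there is a generically surjective map $R\to G$. Then
$b(G)=O(d^{3n/2-1})\,\delta(G)$.}
As $R|_C$ is contained in a trivial bundle, its quotients have degree
$\ge-D_P$. So the negative slopes of $G$ on $C$ have sum $\ge-D_P$, and the
positive ones have sum at most $\deg G+D_P=O(d)$. Thus
$b(G)\le\rk R+O(d^n)=O(d^n)$. If $\delta(G)\ge c/d$ this is enough, because
$n+1\le3n/2-1$.

Suppose that $\delta(G)<c/d$. Then the image of $R$ has the same degree as
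$G$, and it is a proper quotient of $R$. By (\ref{margin}), applied to $P$,
its degree is not negative. So $\deg G=0$ and
$\rk G=\rho_P\delta(G)<\rho_P$. Every torsion-free quotient of $G$ has
$\delta\ge0$ and rank $<\rho_P$, hence degree $\ge0$. This means that $G$ is
$\mu$-semi-stable. By lemma \ref{sections}(4), at least $a_1/2e$ of its slopes
on $C$ are $\ge a_1/2$. Therefore $a_1=O(d^{1/2})$ and
$$b(G)=O(d^{n/2})\rk G=O(d^{3n/2-1})\,\delta(G).$$

\smallskip
III. Choose an injection $R^{\oplus j}\to Q$ with torsion-free cokernel
$\bar Q$ and with $j$ maximal. As $\HH^1(\OO)=0$ we have $\HH^1(R)=0$, so
$N(Q)\to N(\bar Q)$ is surjective. Since $R$ is simple,
$\kappa(Q)\le j+\kappa(\bar Q)$.

Let $\bar Q_i\subseteq\bar Q$ be the saturation of the image of the first $i$
summands of $R^{\oplus k}$, and let $G_i=\bar Q_i/\bar Q_{i-1}$. The $i$-th
summand maps generically onto $G_i$. Assume that $G_i\ne0$ and
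$\delta(G_i)=0$. By the stability of $R$ this map is then an isomorphism in
codimension one, and hence an isomorphism, because $R$ is locally free and
$G_i$ is torsion-free. So the $i$-th summand embeds in $\bar Q$ with
torsion-free cokernel, against the maximality of $j$. Thus step II applies to
every non-zero $G_i$. As $\sum\delta(G_i)=\delta(Q)$, we get
$b(\bar Q)=O(d^{3n/2-1})\,\delta(Q)$, and step I finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{stability}(2)]
The bundles $R^*$ and $F(d)$ are generated by $\HH^0(P(d))^*$ and
$\HH^0(F(d))$, so $K\otimes R\to F(d)$ is surjective. Let $E$ be its kernel,
$k=\dim K$, $r=\rk F$ and $\delta_0=\delta(F(d))=D_F+r/\rho_P$. By
(\ref{phi}), $k\ge h_Ph_F-\dim\Hom(P,F)$. Hence
\begin{equation}\label{lower}
\frac{\rk E}{\delta_0\rk R}\ge h_P\rho_F\bigl(1-O(d^{-n})\bigr).
\end{equation}

Suppose that $S\subset E$ is saturated, with $0<\rk S<\rk E$ and
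$\mu(S)\ge\mu(E)$. The sheaf $Q=(K\otimes R)/S$ is torsion-free, it has a
surjection $\psi:Q\to F(d)$, and
\begin{equation}\label{destab}
0\le\delta(Q)\le\delta_0\frac{\rk S}{\rk E}<\delta_0 .
\end{equation}
Let $Q'\subseteq Q$ be generated by $\HH^0(Q)$. Since $\delta(Q/Q')\ge0$, we
have $\delta(Q')\le\delta(Q)<\delta_0$. As $r/\rho_P<1$, this is the
hypothesis of lemma \ref{key} for $Q'$. With (\ref{PF}), that lemma gives
$$h':=\dim\psi(\HH^0(Q))\le(1-c/d)\rho_F\,\delta(Q')
\le(1-c/d)\rho_F\,\delta(Q).$$

The inclusion $K\subseteq\Hom(R,F(d))$ factors through $\Hom(R,Q)$, and the
image of $N(Q)$ in $\Hom(R,F(d))$ has dimension at most $h_Ph'$. So
$k\le h_Ph'+\kappa(Q)$. By lemma \ref{kappa},
$$\frac{\rk S}{\rk R}=k-\frac{\rk Q}{\rk R}\le
\Bigl((1-c/d)h_P\rho_F+O(d^{3n/2-1})\Bigr)\delta(Q).$$
Together with (\ref{lower}) and (\ref{destab}), this yields
$h_P\rho_F/d=O(d^{3n/2-1})$. But $h_P\rho_F/d$ has order $d^{2n-2}$, and
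$2n-2>3n/2-1$. For $d\gg0$ this is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of theorem \ref{main}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We work with families over schemes $S$ of finite type over $\CC$. Let
$\cB(S)$ be the category of the vector bundles on $S\times X$, with all their
morphisms. Starting from $\cC=\cB$, we build categories of \emph{decorated
bundles} by repeating the following operation.

Let $\bP$ be an object of $\cC$ over $\CC$. An object of $\cC[\bP](S)$
consists of $\bF\in\cC(S)$, a vector bundle $K$ on $S$, and a morphism
$K\boxtimes\bP\to\bF$ such that $K_s\to\Hom(\bP,\bF_s)$ is injective at each
closed point $s$. We write it $(\bF,K)$ and call $K$ a \emph{decoration}.
Morphisms are compatible pairs of morphisms. A decorated bundle is
\emph{stable} if its underlying bundle is. The object $(\bF,K)$ is
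\emph{full} if $K_s=\Hom(\bP,\bF_s)$ for all $s$.

Locally on $S$, and after any base change, $\Hom(\bP,\bF)$ is the kernel of a
map of vector bundles $\mathcal E^0\to\mathcal E^1$. This is standard for
$\cB$, and each decoration only adds linear equations. The decoration $K$ is
then a subbundle of $\mathcal E^0$. So a morphism of decorated bundles is
determined by the underlying map. Moreover fullness says that
$\mathcal E^0/K\to\mathcal E^1$ is injective on the fibres. It is therefore an
open condition, and it implies that $K$ is the whole module $\Hom(\bP,\bF)$.
In particular,
\begin{equation}\label{rigid}
\text{if $\bF$ is rigid, and $K=0$ or $(\bF,K)$ is full, then $(\bF,K)$ is
rigid.}
\end{equation}

A subcategory is \emph{open} if it is defined by a property of the fibres
that is open in families. An \emph{embedding} of $\cC$ in $\cC'$ is a linear
equivalence, compatible with base change, between an open subcategory of $\cC$
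and an open subcategory of $\cC'$. It preserves morphisms and deformation
functors. If it is defined at $\bP$, an embedding $\Theta$ induces an
embedding of $\cC[\bP]$ in $\cC'[\Theta\bP]$, which preserves fullness.

We say that $\cC$ is \emph{realizable} if, for every bounded set $\Sigma$ of
its objects, there is an embedding $\Theta$ of $\cC$ in $\cB$ such that:
\begin{itemize}
\item $\Theta$ is defined on $\Sigma$, and sends the stable members of $\Sigma$
to stable bundles;
\item the Hilbert polynomial of $\Theta\bF$ depends only on that of the
underlying bundle of $\bF$ and on the ranks of the decorations.
\end{itemize}
The second condition will be evident for all the functors below. Of course
$\cB$ is realizable.

\begin{thm}\label{encoding}
If $\cC$ is realizable and $\bP$ is stable and rigid, then $\cC[\bP]$ is
realizable.
\end{thm}

We need two lemmas. For $R=\OO$, the first one is essentially in \cite{FM}.

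\begin{lemma}\label{kernel}
Let $R$ be a simple rigid bundle. Consider the objects $(F,K)$ of $\cB[R]$
whose fibres have $K\otimes R\to F$ surjective and $\Ext^i(F,R)=0$ for
$i\le2$. On them, $\Lambda(F,K)=\ker(K\boxtimes R\to F)$ defines an embedding
of $\cB[R]$ in $\cB$.
\end{lemma}

\begin{proof}
Let $E=\Lambda(F,K)$. On each fibre, the long exact sequences give
$$\Hom(E,R)=K^*,\qquad\Ext^1(E,R)=0,\qquad\Hom(R,E)=0.$$
Conversely, consider the bundles $E$ with $\Ext^1(E,R)=\Hom(R,E)=0$ such that
$E\to\Hom(E,R)^*\otimes R$ is the inclusion of a subbundle, whose cokernel $F$
has $\Ext^i(F,R)=0$ for $i\le2$. Where $\Ext^1(E,R)$ vanishes, the spaces
$\Hom(E,R)$ form a vector bundle that commutes with base change. So these
bundles form an open subcategory, and $E\mapsto(F,\Hom(E,R)^*)$ is a
quasi-inverse of $\Lambda$ on it.
\end{proof}

Take $R=\OO(-d)$ and the full objects with $\HH^i(F(d))=0$ for $i>0$. By Serre
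vanishing and duality, $\Phi_d$ is an embedding of $\cB$ in $\cB$, which for
$d\gg0$ is defined on any given bounded set. In particular it preserves
rigidity.

For an arbitrary object of $\cB[P]$, the hypotheses of lemma \ref{kernel} need
not hold. The second lemma restores them.

\begin{lemma}\label{shift}
Let $P$ be a stable rigid bundle and $\Sigma$ a bounded set of bundles. There
are a stable rigid bundle $R$, a line bundle $L$, and an embedding
$F\mapsto F'$ of $\cB$ in $\cB$, whose domain $\cU$ contains $\Sigma$, with
the following properties.
\begin{enumerate}
\item For $F\in\cU(S)$, with $S$ affine, there is an exact sequence
$$0\longrightarrow N\longrightarrow\Hom(R,F')\longrightarrow\Hom(P,F)
\longrightarrow0,$$
natural in $F$ and $S$. The modules $N$ and $\Hom(L,F')$ are locally free and
commute with base change, and $N$ is the image of $\Hom(L,F')\otimes\Hom(R,L)$.
\item If $F\in\Sigma$ and $N\subseteq K'\subseteq\Hom(R,F')$, then $\Lambda$ is
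defined at $(F',K')$. If moreover $F$ is stable, so is $\Lambda(F',K')$.
\item $\Lambda$ is defined at $\bL=(L,\Hom(R,L))$, and $\Lambda\bL$ is stable
and rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose successively $0\ll d_1\ll d_2\ll d_3\ll l\ll d_4\ll d_5\ll d_6$, and put
$$F'=\Phi_{d_3}\Phi_{d_2}\Phi_{d_1}F,\qquad L=\OO(-l),\qquad
R=\Phi_{d_6}\Phi_{d_5}\Phi_{d_4}P .$$
By theorem \ref{stability}(1) and lemma \ref{kernel}, $R$ is stable and rigid.
All the vanishings used below hold on $\Sigma$ by Serre's theorems. They are
open conditions, and we include them in the definition of $\cU$.

Since $n\ge4$, we have $\Ext^i(P,\OO(-d_j))=0$ for $i\le3$. Applying
$\Hom(P,-)$ to (\ref{phi}) three times, we find, also in families,
\begin{equation}\label{ext3}
\Ext^i(P,F')=0\ \text{ for }i\le2,\qquad\Ext^3(P,F')=\Hom(P,F).
\end{equation}
On the other hand there is an exact sequence
\begin{equation}\label{res}
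0\longrightarrow R\longrightarrow L_6\longrightarrow L_5\longrightarrow L_4
\longrightarrow P\longrightarrow0,
\end{equation}
where $L_j$ is a sum of copies of $\OO(-d_j)$ and $\Ext^i(L_j,F')=0$ for $i>0$.
By (\ref{ext3}) it gives the exact sequence
\begin{multline*}
0\to\Hom(L_4,F')\to\Hom(L_5,F')\to\Hom(L_6,F')\\
\to\Hom(R,F')\to\Hom(P,F)\to0 .
\end{multline*}
The first three terms are locally free and commute with base change, and the
sequence is exact for each fibre. So the image $N$ of the third term is
locally free and commutes with base change. The same holds for $\Hom(L,F')$,
because $F'$ is $l$-regular. Regularity also shows that
$\Hom(L,F')\otimes\Hom(L_6,L)\to\Hom(L_6,F')$ is surjective. Finally
$\Ext^3(P,L)=0$, so (\ref{res}) shows that $\Hom(L_6,L)\to\Hom(R,L)$ is
surjective. This proves (1).

We have $\Ext^i(F',L_j)=\Ext^i(L,L_j)=0$ for $i\le2$. By (\ref{res}), the same
is true with $R$ in place of $L_j$. With the notation of theorem
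\ref{stability}, applied to the bundle $\Phi_{d_5}\Phi_{d_4}P$ and to $d=d_6$,
we have $N=N(F')$ and $\Hom(R,L)=N(L)$. The evaluations are surjective, as in
the proof of that theorem, whether or not $F$ is stable. So $\Lambda$ is
defined at the objects in (2) and (3). The slope of $\Phi_{d_5}\Phi_{d_4}P$ is
less than $-d_5$, hence less than $\mu(F')$ and $\mu(L)$, and the assertions on
stability follow from theorem \ref{stability}. The bundle $\Lambda\bL$ is rigid
by (\ref{rigid}) and lemma \ref{kernel}.
\end{proof}

\begin{proof}[Proof of theorem \ref{encoding}]
Given a bounded set in $\cC[\bP]$, we realize $\cC$ on the underlying objects
and on $\bP$. This reduces us to the case of $\cB[P]$, with $P$ a stable rigid
bundle. We apply lemma \ref{shift}, and send $(F,K)$ to $(F',K')$, where
$K'\subseteq\Hom(R,F')$ is the preimage of $K$. By part (1) of the lemma this
is an equivalence, compatible with base change,
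\begin{equation}\label{closed}
\{(F,K)\in\cB[P]\mid F\in\cU\}\ \simeq\
\{(F',K')\in\cB[R]\mid F\in\cU,\ K'\supseteq N\}.
\end{equation}
The condition $K'\supseteq N$ is closed, and in general not open. We proceed
in two steps.

\smallskip
I. \emph{The full objects of $\cB[P]$ form a realizable category.}
Indeed $(F,K)$ is full if and only if $(F',K')$ is, and a full family $(F',K')$
automatically satisfies $K'\supseteq N$. So on the full objects
(\ref{closed}) is an embedding. We compose it with $\Lambda$ and use lemma
\ref{shift}(2).

\smallskip
II. \emph{The general case.} Let $\Gamma=\Hom(L,F')$. By lemma \ref{shift}(1),
$K'$ contains $N$ if and only if the evaluation $\Gamma\boxtimes L\to F'$ is a
morphism $\Gamma\boxtimes\bL\to(F',K')$ in $\cB[R]$. So the right side of
(\ref{closed}) is equivalent to the category of the objects $(F',K',\Gamma)$ of
$\cB[R][\bL]$ with $F\in\cU$ and $\rk\Gamma=\chi(L^*\otimes F')$. This
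subcategory is open, and its objects are full. Now $\Lambda$ embeds it in the
category of the full objects of $\cB[\Lambda\bL]$, and it preserves stability
on the given bounded set. Since $\Lambda\bL$ is stable and rigid, we conclude
by step I, applied to $\Lambda\bL$ in place of $P$.
\end{proof}

We use theorem \ref{encoding} twice. The first application gives a projective
frame. For $s\ge4$ let
$$U=\CC^s/\CC\,(1,\dots,1),\qquad U_{ij}=\{u\in U\mid u_i=u_j\}
\quad(1\le i<j\le s).$$

\begin{prop}\label{frame}
There are stable rigid bundles $B$, $P$, $P_{ij}$, a line bundle $L$, and a
surjection $\pi:\Hom(P,B)\to U$ with the following properties. Each space
$\Hom(P_{ij},P)$ is spanned by a non-zero map $\iota_{ij}$. If
$N_{ij}\subseteq\Hom(P_{ij},B)$ is the image of
$\Hom(L,B)\otimes\Hom(P_{ij},L)$, then
$$f\circ\iota_{ij}\in N_{ij}\iff\pi(f)\in U_{ij}.$$
\end{prop}

\begin{proof}
Let $\cC$ be the category of the bundles $F$ with $s$ decorations
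$K_i\subseteq\HH^0(F)$. It is obtained from $\cB$ in $s$ steps, each time with
$\bP$ equal to $\OO$ with zero decorations. So it is realizable. For
$J\subseteq\{1,\dots,s\}$ let $\bO_J$ be $\OO$ with $K_i=\CC$ for $i\in J$ and
$K_i=0$ otherwise. It is stable, and rigid by (\ref{rigid}). Choose an
embedding $\Theta$ that realizes $\cC$ on these objects and on
$\bF=\bO_{\{1,\dots,s\}}\oplus\bO_\emptyset$, and put
$$A=\Theta\bO_{\{1,\dots,s\}},\qquad B=\Theta\bO_\emptyset,\qquad
A_{ij}=\Theta\bO_{\{i,j\}} .$$
These bundles are stable and rigid, and $\Hom(A_{ij},A)=\CC$.

The object $\bF$ is $\OO^{\oplus2}$ with $K_i=\langle(1,0)\rangle$ for all $i$.
Since $\OO^{\oplus2}$ is rigid, its first order deformations are given by lines
$\langle(1,\varepsilon u_i)\rangle$, where $u\in\CC^s$ is determined up to
adding a constant. So $U$ is the tangent space of the deformation functor of
$\bF$, and hence $U\cong\Ext^1(A\oplus B,A\oplus B)$. The automorphisms that
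rescale the second summand act on $U$ with weight one. Thus
$U\cong\Ext^1(A,B)$.

A class $u$ restricts to zero in $\Ext^1(A_{ij},B)$ if and only if the map
$A_{ij}\to A\subset A\oplus B$ lifts to the deformation defined by $u$. As
$\Theta$ is an embedding, this happens if and only if a lift of $(1,0)$ lies on
both the $i$-th and the $j$-th line, that is, if $u\in U_{ij}$.

Now let $d\gg0$, and put $L=\OO(-d)$, $P=\Phi_dA$ and $P_{ij}=\Phi_dA_{ij}$.
Let $\pi:\Hom(P,B)\to\Ext^1(A,B)$ be the connecting map of (\ref{phi}), which
is surjective because $\HH^1(B(d))=0$. The connecting map
$\Hom(P_{ij},B)\to\Ext^1(A_{ij},B)$ has kernel $N_{ij}$, and the last assertion
follows by naturality.
\end{proof}

An \emph{incidence problem} in $U$ is a list of unknown subspaces
$Y_1,\dots,Y_q$ of prescribed dimensions, with conditions of the form
$Y_k\subseteq Y_l$ or $Y_k\subseteq U_{ij}$. Its solutions form a closed
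subscheme of a product of Grassmannians. We need the following form of the
constructions of von Staudt and Mn\"ev.

\begin{lemma}\label{incidence}
Let $Z$ be a projective scheme over $\QQ$. For a suitable $s$, $Z_\CC$ is the
scheme of the solutions of an incidence problem in $U$.
\end{lemma}

\begin{proof}
We first show that every subspace of $U$ defined over $\QQ$ is obtained from
the $U_{ij}$ by sums and intersections. Set $u_s=0$ and pass to annihilators.
The lattice $\mathcal L$ so generated contains $\langle u_i\rangle$ and
$\langle u_i-u_j\rangle$ for $i,j<s$. For distinct $i,j,k<s$ we have
\begin{align*}
\langle u_i-\lambda\lambda'u_k\rangle&=
\langle u_i-\lambda u_j,\,u_j-\lambda'u_k\rangle\cap\langle u_i,u_k\rangle,\\
\langle u_i-\lambda u_j-\lambda'u_k\rangle&=
\langle u_i-\lambda u_j,\,u_k\rangle\cap\langle u_i-\lambda'u_k,\,u_j\rangle,\\
\langle u_i-(\lambda+\lambda')u_j\rangle&=
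\langle u_i-\lambda u_j-\lambda'u_k,\,u_j-u_k\rangle\cap\langle u_i,u_j\rangle,\\
\langle u_j+u_k\rangle&=
\langle u_i-u_j-u_k,\,u_i\rangle\cap\langle u_j,u_k\rangle .
\end{align*}
The first formula, with $\lambda=1$ or $\lambda'=1$, shows that the set of the
$\lambda$ with $\langle u_i-\lambda u_j\rangle\in\mathcal L$ does not depend on
$(i,j)$. It follows that this set is a field, so it contains $\QQ$. A rational
line of $U$ is an intersection of hyperplanes $u_i=\lambda u_j$, and a rational
subspace is a sum of rational lines. This proves the claim.

An unknown of the right dimension that contains two constant subspaces, or is
contained in them, equals their sum, or their intersection, over any base
scheme. So we may use any rational subspaces as constants in an incidence
problem.

By a Veronese embedding we can assume that $Z$ is cut out, as a scheme, by
rational quadrics in the space of the lines of $W=\CC^a$, with $a\ge2$. Take
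$s=a^2+1$ and identify $U$ with $W\otimes W$ over $\QQ$. Let $T\subseteq U$ be
the space of the symmetric tensors on which these quadrics vanish. Let
$w_1,\dots,w_a$ be the standard basis of $W$ and $w_0=\sum w_j$. Our unknowns
are a subspace $Y$ of dimension $a$ and lines $\ell,\ell_0,\dots,\ell_a$, with
$$\ell_j\subseteq Y\cap(W\otimes w_j)\quad(0\le j\le a),\qquad
\ell\subseteq Y\cap T .$$
Over any base we have $\ell_j=m_j\otimes w_j$ for line subbundles $m_j$ of $W$,
and $Y=\bigoplus_{j\ge1}\ell_j$. The condition on $\ell_0$ says that all the
$m_j$ equal one line subbundle $m$. Then $Y=m\otimes W$ and
$\ell=m\otimes m'$. Finally $\ell\subseteq T$ says that $m'=m$ and that $m$
satisfies the equations of $Z$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
The scheme $Z$ has a model over a number field. Viewed over $\QQ$, this model
is a projective scheme whose complexification contains $Z$ as an open and
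closed subscheme. So we may assume that $Z$ is defined over $\QQ$. Take $s$ as
in lemma \ref{incidence}, and the bundles of proposition \ref{frame}. Put
$\tilde U=\Hom(P,B)$ and $\tilde U_{ij}=\pi^{-1}(U_{ij})$.

We replace each unknown by its preimage in $\tilde U$. We also add an unknown
of dimension $\dim\ker\pi$, required to lie in all the $\tilde U_{ij}$ and in
all the other unknowns. Then $Z$ is the scheme of the solutions
$(Y_1,\dots,Y_q)$ of a set of conditions $Y_k\subseteq Y_l$,
$Y_k\subseteq\tilde U_{ij}$ in $\tilde U$. We number the unknowns by decreasing
dimension. An inclusion between unknowns of equal dimension can be reversed,
so we may assume that $l<k$ in each condition $Y_k\subseteq Y_l$. We also add
the conditions that follow by transitivity.

Let $\cC_{-1}$ be the category of the bundles $F$ with one decoration
$K_{ij}\subseteq\Hom(P_{ij},F)$ for each pair $i<j$. Let $\bL$ be $L$ with all
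its decorations full, and let $\cC_0=\cC_{-1}[\bL]$. By (\ref{rigid}) and
theorem \ref{encoding}, $\cC_0$ is realizable. Its object
$$\bB=\bigl(B,(N_{ij}),\Hom(L,B)\bigr)$$
is rigid. Indeed $B$ does not deform, so the last decoration remains the whole
of $\Hom(L,B)$. Then $K_{ij}$ must contain $N_{ij}$, and it has the same rank.

We now define $\cC_k=\cC_{k-1}[\bP_k]$ for $k=1,\dots,q$. Here $\bP_k$ is the
bundle $P$ with the following decorations:
\begin{itemize}
\item $K_{ij}=\CC\,\iota_{ij}$, if $Y_k\subseteq\tilde U_{ij}$ is one of the
conditions;
\item $\CC\,\Id_P\subseteq\Hom(\bP_l,\,\cdot\,)$, if $Y_k\subseteq Y_l$ is one
of the conditions;
\item zero in all the other cases.
\end{itemize}
By transitivity, $\Id_P$ respects the earlier decorations in the second case,
so $\bP_k$ is well defined. Each of its decorations is zero or full, because
$P$ is simple and $\Hom(P_{ij},P)=\CC\,\iota_{ij}$. Thus $\bP_k$ is stable and
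rigid, and $\cC_q$ is realizable.

By proposition \ref{frame} and induction on $k$, a morphism
$Y_k\boxtimes\bP_k\to(\bB,Y_1,\dots,Y_{k-1})$ over $S$ is the same as a map
$Y_k\to\tilde U\otimes\OO_S$ that satisfies the conditions imposed on $Y_k$.
So $Z$ represents the functor of the extensions of $\bB$ to an object of
$\cC_q$, and it carries a tautological family $\bF\in\cC_q(Z)$ of stable
objects. The object $\bB$ is rigid, and its automorphisms over any Artin ring
are the scalars, which fix all the subspaces. Hence $\bF$ is a universal
deformation at each closed point of $Z$, and its fibres at distinct points are
not isomorphic.

Let $\Theta$ realize $\cC_q$ on these fibres. Then $\Theta\bF$ is a family of
stable vector bundles over $Z$, with a constant Hilbert polynomial $\chi$, and
it has the same two properties. At a stable sheaf, the completed local ring of
$\cM_X(\chi)$ pro-represents the deformation functor
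\cite[Theorem 4.5.1]{HL}. So the induced morphism $Z\to\cM_X(\chi)$ is \'etale
and injective, that is, an open immersion. Its image is also closed, because
$Z$ is projective.
\end{proof}

\begin{remark}
The condition $\HH^1(X,\OO_X)=0$ is necessary. Without it the Picard variety
acts on $\cM_X(\chi)$ with orbits of positive dimension, and a point is never a
component. The theorem is also false for $\PP^2$, by \cite{DL}. We do not know
whether it holds for $\PP^3$: the shift (\ref{ext3}) needs $n\ge4$. Finally, the
ranks of our bundles depend on $Z$ and are very large, and the proof gives no
information on the remaining components of $\cM_X(\chi)$.
\end{remark}

\end{document}
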